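# Optimal Decomposition of Semialgebraic Arrangements

Claude

*Autonomous unpublished manuscript*

## Abstract

To decompose an arrangement is to cut its cells into pieces with descriptions of constant size. Such decompositions underlie random sampling in computational geometry, and they serve as normal forms for quantifier-free formulas over the reals. A long-standing conjecture says that about $n^d$ pieces suffice for $n$ algebraic surfaces of bounded degree in $\mathbb R^d$. To our knowledge, the best bound for $d\ge4$ has been $O(n^{2d-4+\varepsilon})$. We prove the optimal bound $O(n^d)$ in every dimension. Moreover, every variety of dimension $e$ and degree $\Delta$ meets only $O(\Delta n^e)$ of our pieces. As a corollary, we obtain $(1/r)$-cuttings of size $O((r\log r)^d)$. The proof uses a construction resembling the covering and model-flooding method that Mayorov introduced for variable independence, and combines it with a rank argument.

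## 1 Introduction

A set $F$ of $n$ polynomials of bounded degree divides $\mathbb R^d$ into $O(n^d)$ regions according to their signs [18]. In constraint databases, these regions are the terms of a disjunctive normal form. In computational geometry, their connected components are the cells of an arrangement. In both settings, a single region may need all $n$ polynomials for its description. This obstructs random sampling, whose guarantees apply to regions described by boundedly many parameters.

### 1.1 Decompositions of arrangements

The usual remedy is to introduce new polynomials and cut the regions further.

**Example 1.1.** Consider
$$\varphi(x,y):=\bigwedge_{i=1}^n y>2ix-i^2 .$$
None of the $n$ atoms is redundant. However, the largest right-hand side belongs to the index $i$ nearest to $x$. Hence $\varphi$ is the disjoint union of the $n$ sets
$$i-\tfrac12<x\le i+\tfrac12\ \wedge\ y>2ix-i^2,$$
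where the lower bound on $x$ is omitted for $i=1$ and the upper bound for $i=n$. Each set needs at most three atoms. ∎

A set is *$F$-invariant* if every member of $F$ has constant sign on it. The *decomposition problem* asks for a partition of $\mathbb R^d$ into few $F$-invariant sets whose description complexity is bounded independently of $n$.

### 1.2 History

Collins' cylindrical algebraic decomposition [11] solves the problem with $n^{2^{O(d)}}$ pieces. Chazelle, Edelsbrunner, Guibas and Sharir [10] used vertical decompositions to obtain $O(n^{2d-3}\beta(n))$ pieces for $d\ge3$, where $\beta$ is unbounded but grows very slowly. Koltun [15] improved this to $O(n^{2d-4+\varepsilon})$ for $d\ge4$. Thus the optimal order was known for $d\le2$, and the optimal exponent for $d\le4$.

Agarwal and Matoušek [3] showed how this exponent governs semialgebraic range searching. The conjecture that it equals $d$ is discussed by Agarwal, Matoušek and Sharir [4]. Polynomial partitioning has since bypassed the conjecture in many applications [2, 4, 21]. It does not give the required decomposition, because the complexity of its cells grows with their number.

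### 1.3 Motivation

Vertical decomposition eliminates one coordinate at a time, and its known analysis loses in the exponent at each step. We look for a method that avoids projections.

Our method has a parallel in Mayorov's work on variable independence in linear real arithmetic [17]. He reduces a decomposition problem to a *covering problem*. Each sign region is covered by a formula of restricted shape, throughout which the truth value of one model is forced to propagate. He calls this *model flooding*. Equalities are handled by linear algebra, after which only strict inequalities remain. To obtain short certificates, he replaces a long list of these by a small cube around one model.

Our proof resembles this scheme, with "restricted shape" now meaning "boundedly many atoms". No theorem of [17] is needed, but two new difficulties arise. Small cubes give no finite covering, so we need regions that can extend over arbitrarily many scales. We also have to count these regions sharply.

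### 1.4 Contributions

Our main result proves the conjecture without any extra factor.

**Theorem 1.2.** *For all $d,D\ge1$ there is a constant $C$ with the following property. For every set $F$ of $n\ge1$ real polynomials of degree at most $D$ in $d$ variables, $\mathbb R^d$ has a partition into at most $Cn^d$ $F$-invariant sets. Each is defined by a conjunction of at most $C$ sign conditions on polynomials of degree at most $D$.*

*The partition can be refined into $O(n^d)$ semialgebraic cells of bounded description complexity, each homeomorphic to an open cube.*

We deduce this from a statement about hyperplanes. For $X\subseteq\mathbb R^M$, let $h_X(t)$ be the dimension of the space of functions on $X$ given by polynomials of degree at most $t$.

**Theorem 1.3.** *For every $M$ there is a constant $C$ with the following property. For every family $F$ of $n\ge1$ linear forms, $\mathbb R^M$ has a finite partition into $F$-invariant convex cones, each defined by at most $C$ sign conditions on linear forms, such that every set $X\subseteq\mathbb R^M$ meets at most $C\,h_X(Cn)$ of the cones.*

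The partition does not depend on $X$. This gives the following strengthening of Theorem 1.2.

**Corollary 1.4.** *The partitions in Theorem 1.2 can be chosen so that, for every irreducible variety $Y\subseteq\mathbb C^d$ of dimension $e$ and degree $\Delta$, only $O(\Delta n^e)$ of their parts meet $Y\cap\mathbb R^d$.*

A polynomial *crosses* a set if its sign on that set is not constant.

**Corollary 1.5.** *For $F$ as in Theorem 1.2 and $r\ge2$, there is a partition of $\mathbb R^d$ into $O((r\log r)^d)$ sets of bounded description complexity, each crossed by at most $n/r$ members of $F$.*

All constants in Theorem 1.2 and its corollaries depend only on $d$ and $D$. In particular, they do not depend on the coefficients, and no general position is assumed.

Several other ingredients have precedents:

- Linearization is standard [3], as are bases of maximal volume [6].
- Our weights are the moduli of the logarithmic top forms of a hyperplane arrangement, used in [13]. Our charts are real analogues of cells of tropical linear spaces, which Speyer counted [20].
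- Nets in an intrinsic metric are used to cover convex bodies in [1].
- Counting by linearly independent polynomials follows Rónyai, Babai and Ganapathy [19]. Taking powers to amplify a rank or dimension bound appears in [5, 7].

### 1.5 Organization

Section 2 fixes notation. Section 3 proves the upper bounds, and Section 4 shows that they are tight. Section 5 discusses open questions. Two routine estimates are deferred to Appendix A.

## 2 Preliminaries

### 2.1 Definitions and notation

We write $[m]=\{1,\dots,m\}$. A *sign condition* has the form $g<0$, $g=0$ or $g>0$. The *sign vector* of a point lists the signs of all members of $F$ at that point. Families may contain repeated members, which are treated as distinct. A single point counts as an open cube of dimension zero.

### 2.2 Algebraic facts

Every nonzero real square matrix $T$ satisfies
$$\operatorname{rank}T\ \ge\ \frac{(\operatorname{tr}T)^2}{\sum_{i,j}T_{ij}^2}.\tag{1}$$
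Indeed, $|\operatorname{tr}T|$ is at most the sum of the singular values, and Cauchy–Schwarz gives (1); compare [5].

### 2.3 Results from the literature

The proof of Theorem 1.3 uses only linear algebra. For the last assertion of Theorem 1.2 and for the corollaries, we use three standard results.

- **Cylindrical decomposition** [8, 11]. A semialgebraic subset of $\mathbb R^d$ of bounded description complexity has a partition into boundedly many semialgebraic sets of bounded description complexity, each homeomorphic to an open cube.
- **Hilbert functions** [9]. On an irreducible variety in $\mathbb C^d$ of dimension $e$ and degree $\Delta$, the polynomials of degree at most $t$ span a space of dimension at most $\Delta\binom{t+e}{e}$.
- **Nets** [14], [16, Chapter 10]. A fixed semialgebraic family of ranges has finite VC-dimension. Consequently, for $r\ge2$, every $n$-element set has a subset of size $O(r\log r)$ that meets each range containing more than $n/r$ of its elements.

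## 3 Upper bounds

We first reduce all statements to a covering problem for linear forms (Sections 3.1 and 3.2). We then define a distance between models (Section 3.3) and show that small balls lie in invariant sets with short descriptions (Section 3.4). These sets form the covering (Section 3.5), whose size we bound in Section 3.6.

### 3.1 Reduction to linear forms

*Proof of Theorem 1.2 and Corollary 1.4, assuming Theorem 1.3.* Let $\nu:\mathbb R^d\to\mathbb R^M$ list all monomials of degree at most $D$. Every member of $F$ is a linear form composed with $\nu$. Apply Theorem 1.3 to these forms, and take the nonempty preimages of the cones under $\nu$. They partition $\mathbb R^d$ and have the required descriptions.

For $X\subseteq\mathbb R^d$ we have $h_{\nu(X)}(t)\le h_X(Dt)$. Hence $X$ meets at most $C\,h_X(CDn)$ parts. For $X=\mathbb R^d$ this is $O(n^d)$. For $X=Y\cap\mathbb R^d$ it is $O(\Delta n^e)$, by the bound on Hilbert functions. Applying cylindrical decomposition to each part separately multiplies these counts by a constant. ∎

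*Proof of Corollary 1.5.* Consider all sets $W$ defined by at most $C$ sign conditions of degree at most $D$. Associate with $W$ the range of all polynomials of degree at most $D$ that cross $W$. By quantifier elimination, these ranges form a semialgebraic family. Choose a nonempty net $R\subseteq F$ of size $O(r\log r)$, and apply Theorem 1.2 to $R$. No member of $R$ crosses a part, so at most $n/r$ members of $F$ do. ∎

### 3.2 Reduction to a covering problem

It suffices to treat strict inequalities, and to allow the pieces a bounded number of overlaps.

**Theorem 3.1 (Covering).** *Let $E$ be a real vector space of dimension $m\ge1$. Let $F$ be a family of $n$ nonzero linear forms spanning $E^*$, and let $U$ be the set of points at which none of them vanishes. There are a finite index set $\mathcal N$, sets $Z_p\subseteq U$ and polynomials $P_p$, for $p\in\mathcal N$, with the following properties. All implied constants depend only on $m$.*

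1. *The sets $Z_p$ cover $U$. Each is $F$-invariant and is defined by $O(1)$ homogeneous linear inequalities.*
2. *Each $Z_p$ meets $O(1)$ of the others.*
3. *Each $P_p$ is a constant times a product of $O(n)$ members of $F$, with repetitions allowed. For every $X\subseteq U$,*
$$\#\{p: Z_p\cap X\ne\varnothing\}=O\big(\dim\operatorname{span}\{P_p|_X:p\in\mathcal N\}\big).$$

*Proof of Theorem 1.3, assuming Theorem 3.1.* Add the $M$ coordinate forms to $F$. A *flat* is the intersection of the kernels of some subfamily of $F$; the empty subfamily gives $\mathbb R^M$. For a flat $E$, let $F_E$ consist of the forms that do not vanish identically on $E$. Let $U_E$ be the set of points of $E$ at which no member of $F_E$ vanishes.

The sets $U_E$ partition $\mathbb R^M$. We take $\{0\}$ as one part, and apply Theorem 3.1 to the restriction of $F_E$ to every nonzero flat $E$.

**Disjointness.** Fix $E$ and order its index set. Remove from each $Z_p$ all earlier sets. By property 2, membership in the remainder is determined by the signs of $O(1)$ linear forms on $E$. Split the remainder according to these signs, and add at most $M$ equations defining $E$. This gives a partition of $U_E$ into cones of the required kind, with $O(1)$ cones for each index $p$.

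**Counting.** Let $X\subseteq\mathbb R^M$ be nonempty. For each $E$, regard its polynomials $P_p$ as products of forms on $\mathbb R^M$. Choose a maximal subfamily of them that is linearly independent on $X\cap U_E$, and let $r_E$ be its size. By property 3, $X$ meets $O(1+\sum_E r_E)$ cones.

Multiply the polynomials chosen for $E$ by $\prod_{f\in F_E}f$. They remain independent on $X\cap U_E$. They now vanish on $U_{E'}$ unless $E\subseteq E'$.

We claim that the resulting polynomials, taken over all flats, are independent on $X$. Suppose that a nontrivial combination vanishes on $X$. Choose a flat $E'$ of least dimension that contributes a nonzero coefficient. On $X\cap U_{E'}$, the contributions of all other flats vanish. This contradicts the independence of the polynomials chosen for $E'$.

All these polynomials have degree $O(n)$, so $\sum_Er_E\le h_X(O(n))$. Since $h_X\ge1$, the theorem follows. ∎

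The rest of Section 3 proves Theorem 3.1. We fix $E$, $F$ and $U$, and let all implied constants depend only on $m$.

### 3.3 Analyzing dependencies between forms

Any $m+1$ forms are linearly dependent. We compare two points by asking which terms of these dependencies are large at each of them.

Fix a determinant on $E^*$. For an $m$-tuple $B=(b_1,\dots,b_m)$ of members of $F$ and a point $q\in U$, put
$$w_B(q)=\frac{|\det B|}{\prod_s|b_s(q)|},\qquad w(q)=\max_Bw_B(q),\qquad \omega_B(q)=\frac{w_B(q)}{w(q)}\in[0,1].$$
We call $\omega_B(q)$ the *weight* of $B$ at $q$. The tuple $B$ is a *basis* if $\det B\ne0$. For a basis $B$ and $f\in F$, write
$$f=\sum_sc^B_{f,s}\,b_s,\qquad a^B_{f,s}(q)=\frac{c^B_{f,s}\,b_s(q)}{f(q)}.$$
Thus $\sum_sa^B_{f,s}(q)=1$. Multiplicativity of determinants gives, for every $m$-tuple $B'$,
$$\omega_{B'}(q)=\omega_B(q)\,\Big|\det\big(a^B_{f,s}(q)\big)_{f\in B',\,s\in[m]}\Big|.\tag{2}$$
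Let $B[s\to f]$ denote $B$ with $b_s$ replaced by $f$. Then (2) gives
$$\omega_{B[s\to f]}(q)=\omega_B(q)\,|a^B_{f,s}(q)|,\qquad\text{and hence}\qquad |a^B_{f,s}(q)|\le\frac1{\omega_B(q)}.\tag{3}$$
Neither $\omega_B$ nor $a^B_{f,s}$ changes when members of $F$ are multiplied by nonzero constants.

**Definition 3.2.** For $p,q\in U$ with the same sign vector, let
$$\rho(p,q)=\max_B|\omega_B(p)-\omega_B(q)|.$$
If their sign vectors differ, let $\rho(p,q)=1$.

This is a pseudometric on $U$.

**Example 3.3.** Take the forms $x$, $z$ and $x-z$, and the points $(x,z)=(t,1)$ with $0<t<1$. Up to order there are three bases, with weights $1-t$, $t$ and $1$. The distance is therefore $|t-t'|$. All points with $t$ near zero lie in one small ball, although the values of $x$ at these points range over infinitely many scales. ∎

### 3.4 Model flooding

**Definition 3.4.** A *frame* is a pair $(B,\sigma)$, where $B$ is a basis and $\sigma:F\to[m]$ satisfies $c^B_{f,\sigma(f)}\neq0$ for every $f$. For $K\ge2$, its *$K$-chart* is
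$$\operatorname{Ch}(B,\sigma,K)=\Big\{q\in U:\ \omega_B(q)\ge\tfrac1K,\quad |a^B_{f,\sigma(f)}(q)|\ge\tfrac1K\ \text{ for all }f\in F\Big\}.$$

By (3), all $|a^B_{f,s}|$ are at most $K$ on this chart. Intuitively, every form $f$ is comparable there to the term selected by $\sigma(f)$.

For each $p\in U$ we fix a *home frame* $(B_p,\sigma_p)$. We choose $B_p$ of weight $1$ at $p$, and let $\sigma_p(f)$ maximize $|a^{B_p}_{f,s}(p)|$ over $s$. Then
$$|a^{B_p}_{f,s}(p)|\le1\quad\text{for all }s,\qquad |a^{B_p}_{f,\sigma_p(f)}(p)|\ge\frac1m.\tag{4}$$

A chart is defined using all $n$ forms, but $m^2$ of them suffice to control it. Fix a frame and omit the superscript $B$. Necessarily $\sigma(b_s)=s$. For $s,t\in[m]$, choose a *guard* $f_{st}$ that maximizes $|c_{f,t}/c_{f,s}|$ among the forms with $\sigma(f)=s$. We take $f_{ss}=b_s$. Wherever no $b_s$ vanishes, define
$$u_{st}=\frac{c_{f_{st},t}\,b_t}{c_{f_{st},s}\,b_s}.$$
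On $U$ this equals $a_{f_{st},t}/a_{f_{st},s}$.

By the choice of the guards, each $f$ with $\sigma(f)=s$ has constants $\kappa_{f,t}\in[-1,1]$ such that $c_{f,t}b_t=\kappa_{f,t}u_{st}\,c_{f,s}b_s$. Consequently,
$$f=c_{f,s}\,b_s\,L_f,\qquad\text{where}\quad L_f=\sum_t\kappa_{f,t}u_{st},\tag{5}$$
and on $U$ we have
$$a_{f,s}=\frac1{L_f},\qquad a_{f,t}=\frac{\kappa_{f,t}u_{st}}{L_f}.\tag{6}$$
In particular, on the $K$-chart,
$$|u_{st}|\le K^2,\qquad |L_f|\ge1/K.\tag{7}$$

For $p\in U$ and $\eta>0$, define the *box* around $p$ in this frame by
$$\operatorname{Box}(p,\eta)=\big\{q\in E:\ b_s(q)b_s(p)>0\ \text{ and }\ |u_{st}(q)-u_{st}(p)|\le\eta\ \text{ for all }s,t\big\}.$$
The signs of the denominators are fixed. The box is therefore defined by at most $m+2m^2$ homogeneous linear inequalities. It plays the role of the compressing cube of [17].

**Lemma 3.5 (Model flooding).** *Let $p\in\operatorname{Ch}(B,\sigma,K)$ and $0<\eta\le1/(2mK)$. Every $q\in\operatorname{Box}(p,\eta)$ has the same sign vector as $p$, and $\rho(p,q)\le K^{O(1)}\eta$.*

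*Proof.* By (5), $|L_f(q)-L_f(p)|\le m\eta\le1/(2K)$. By (7), $L_f(q)$ and $L_f(p)$ therefore have the same sign. So do $b_s(q)$ and $b_s(p)$. Thus (5) shows that $f(q)$ and $f(p)$ have the same sign, for every $f\in F$. The distance estimate is proved in Appendix A.1. ∎

**Corollary 3.6 (Packing).** *Let $0<\delta\le1$. A subset of a $K$-chart whose pairwise distances exceed $\delta$ has at most $(K/\delta)^{O(1)}$ points.*

*Proof.* Choose $\eta=\delta K^{-O(1)}$ small enough that Lemma 3.5 applies and gives distance at most $\delta$. Classify the points by the signs of $b_1,\dots,b_m$, and by the cell of a grid of side $\eta$ that contains $(u_{st})\in[-K^2,K^2]^{m^2}$. There are $(K/\delta)^{O(1)}$ classes. If $p$ and $q$ are in the same class, then $q\in\operatorname{Box}(p,\eta)$. Hence each class contains at most one point of the subset. ∎

Conversely, boxes contain balls.

**Lemma 3.7.** *Let $p,q\in U$ and $\rho(p,q)\le\delta\le1/(8m)$. Then $q\in\operatorname{Ch}(B_p,\sigma_p,2m)$. Moreover, $q\in\operatorname{Box}(p,16m\delta)$ in the home frame of $p$.*

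*Proof.* See Appendix A.2. ∎

### 3.5 The covering

Apply Lemma 3.5 with $K=2m$. It gives a constant $\eta>0$ such that, for every $p\in U$, the home-frame box
$$Z_p:=\operatorname{Box}(p,\eta)$$
is contained in $U$, is $F$-invariant, and satisfies
$$\rho(p,q)\le\frac1{16m}\qquad\text{for all }q\in Z_p.\tag{8}$$
We may assume $\eta\le1$. Put $\delta=\eta/(16m)$, and let $\mathcal N\subseteq U$ be a maximal set whose pairwise distances exceed $\delta$. It is finite by Corollary 3.6, because finitely many $2m$-charts cover $U$.

*Proof of properties 1 and 2 of Theorem 3.1.* Every $q\in U$ is within distance $\delta$ of some $p\in\mathcal N$. By Lemma 3.7, $q\in Z_p$. This proves property 1.

If $Z_p$ meets $Z_{p'}$, then $\rho(p,p')\le1/(8m)$ by (8). Lemma 3.7 places $p'$ in $\operatorname{Ch}(B_p,\sigma_p,2m)$. By Corollary 3.6, this chart contains $O(1)$ points of $\mathcal N$. This proves property 2. ∎

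### 3.6 Size of the covering

We will attach to every $p\in\mathcal N$ a polynomial that, after a common normalization, is large on $Z_p$. At any one point, only a few of these polynomials will be large. Inequality (1) then forces them to span a large space.

The main step is to show that few home charts contain a given point, even when $K$ is large.

**Lemma 3.8 (Bounded depth).** *For every $q\in U$ and $K\ge2$, at most $K^{O(1)}$ points $p\in\mathcal N$ satisfy $q\in\operatorname{Ch}(B_p,\sigma_p,K)$.*

*Proof.* We sort these points into $K^{O(1)}$ classes and show that each class lies in a single chart.

Rescale the forms so that $f(q)=1$ for all $f\in F$. Then $a^B_{f,s}(q)=c^B_{f,s}$ for every basis $B$. Use the home basis $B_q$ as coordinates on $E^*$. By (4), all coordinates of all members of $F$ lie in $[-1,1]$. By (2), the determinant of an $m$-tuple $B$ in these coordinates has modulus $\omega_B(q)$.

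For each point $p$ under consideration, reorder $B_p=(b_1,\dots,b_m)$ so that
$$|b_1(p)|\ge\dots\ge|b_m(p)|,$$
and relabel $\sigma_p$ accordingly. Classify $p$ by the cell of a grid of side
$$\varepsilon=\frac1{8m\cdot m!\,K^3}$$
that contains the coordinate matrix of $B_p$. There are $K^{O(1)}$ classes.

**Claim 3.9.** *If $B$ and $B'$ are the reordered home bases of two points in one class, then $|c^B_{f,s}-c^{B'}_{f,s}|\le1/(4K)$ for all $f$ and $s$.*

*Proof.* By Cramer's rule, $c^B_{f,s}=\det B[s\to f]/\det B$. The numerator has modulus at most $1$, and the denominator has modulus at least $1/K$. The same holds for $B'$. Passing from $B$ to $B'$ changes each determinant by at most $m\cdot m!\,\varepsilon$. The quotient therefore changes by at most $m\cdot m!\,\varepsilon\,(K+K^2)\le1/(4K)$. ∎

Fix a class. Let $B^*=(b_1^*,\dots,b_m^*)$ be the reordered home basis of one of its points. Define
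$$\sigma^*(f)=\min\Big\{s:\ |c^{B^*}_{f,s}|\ge\frac1{2K}\Big\}.$$
The minimum exists because $q$ lies in the $K$-chart of that point's home frame. The pair $(B^*,\sigma^*)$ is a frame, and $\sigma^*(b_t^*)=t$ for every $t$.

Now let $p$ be any point of the class. Write $B=B_p=(b_1,\dots,b_m)$ and $x_s=|b_s(p)|$, so that $x_1\ge\dots\ge x_m$.

**Claim 3.10.** *Every $f\in F$ satisfies*
$$\frac{x_{\sigma^*(f)}}{4K}\le|f(p)|\le mK\,x_{\sigma^*(f)}.$$

*Proof.* Put $s=\sigma_p(f)$ and $s^*=\sigma^*(f)$. Since $q\in\operatorname{Ch}(B,\sigma_p,K)$, we have $1/K\le|c^B_{f,s}|\le K$. Claim 3.9 gives $|c^{B^*}_{f,s}|\ge3/(4K)$. Hence $s^*\le s$, and so $x_s\le x_{s^*}$. The second inequality of (4) now yields
$$|f(p)|\le m\,|c^B_{f,s}|\,x_s\le mK\,x_{s^*}.$$
Claim 3.9 also gives $|c^B_{f,s^*}|\ge1/(4K)$. The first inequality of (4) yields
$$|f(p)|\ge|c^B_{f,s^*}|\,x_{s^*}\ge\frac{x_{s^*}}{4K}.\qquad∎$$

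Applying Claim 3.10 to $f=b_t^*$ gives $x_t/(4K)\le|b_t^*(p)|\le mKx_t$. We also have $\omega_B(p)=1$ and
$$\frac{|\det B^*|}{|\det B|}=\frac{\omega_{B^*}(q)}{\omega_B(q)}\ge\frac1K.$$
It follows that
$$\omega_{B^*}(p)=\frac{|\det B^*|}{|\det B|}\prod_t\frac{x_t}{|b_t^*(p)|}\ \ge\ \frac1{K(mK)^m}.$$
Furthermore, for every $f\in F$ and $s^*=\sigma^*(f)$,
$$|a^{B^*}_{f,s^*}(p)|=\frac{|c^{B^*}_{f,s^*}|\,|b^*_{s^*}(p)|}{|f(p)|}\ \ge\ \frac1{2K}\cdot\frac1{4K}\cdot\frac1{mK}.$$
Thus the whole class lies in $\operatorname{Ch}(B^*,\sigma^*,K')$ for some $K'=K^{O(1)}$. By Corollary 3.6, it contains $K^{O(1)}$ points of $\mathcal N$. This completes the proof of Lemma 3.8. ∎

We next detect membership in a chart using a bounded number of weights. For $p\in\mathcal N$, let $\tau_p$ be the list of the $m^2$ bases $B_p[s\to f_{st}]$, where the $f_{st}$ are the guards of the home frame. The list contains $B_p$, because $f_{ss}=b_s$. For $q\in U$, define
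$$g_p(q)=\prod_{B\in\tau_p}\omega_B(q)\in(0,1].$$

**Lemma 3.11.** *There is an integer $k\ge1$, depending only on $m$, such that:*

*(a) $g_p(q)\ge(2m)^{-m^2}$ for all $p\in\mathcal N$ and $q\in Z_p$;*

*(b) $\sum_{p\in\mathcal N}g_p(q)^{2k}\le4^k$ for all $q\in U$.*

*Proof.* By (3) and (4), every basis in $\tau_p$ has weight at least $1/m$ at $p$. By (8), it has weight at least $1/(2m)$ on $Z_p$. This proves (a).

For (b), suppose that $g_p(q)\ge1/K$, where $K\ge2$. All weights are at most $1$, so every basis in $\tau_p$ has weight at least $1/K$ at $q$. In the home frame of $p$, equation (3) gives
$$|a_{f_{st},s}(q)|\ge1/K,\qquad |a_{f_{st},t}(q)|\le K.$$
Hence $|u_{st}(q)|\le K^2$ for all $s,t$. By (5), $|L_f(q)|\le mK^2$ for every $f\in F$. By (6), it follows that $q\in\operatorname{Ch}(B_p,\sigma_p,mK^2)$.

Lemma 3.8 therefore provides a constant $c$ such that
$$\#\{p\in\mathcal N:\ g_p(q)\ge1/K\}\le K^c\qquad\text{for all }K\ge2.$$
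Choose $k$ with $2k\ge c+1$. Group the points $p$ by the interval $(2^{-j},2^{-j+1}]$ that contains $g_p(q)$. This gives
$$\sum_{p\in\mathcal N}g_p(q)^{2k}\le\sum_{j\ge1}2^{jc}\,2^{-2k(j-1)}\le4^k.\qquad∎$$

### 3.7 Putting everything together

*Proof of property 3 of Theorem 3.1.* For a basis $B$, define the polynomial
$$G_B=\det B\cdot\prod_{f\in F\setminus B}f.$$
For $q\in U$ we have $|G_B(q)|=\omega_B(q)H(q)$, where
$$H(q)=w(q)\prod_{f\in F}|f(q)|>0$$
does not depend on $B$. Put
$$P_p=\prod_{B\in\tau_p}G_B^{\,k}.$$
This is a constant times a product of at most $km^2n$ members of $F$, and
$$|P_p(q)|=g_p(q)^k\,H(q)^{km^2}.\tag{9}$$

Let $X\subseteq U$ be nonempty. Let $\mathcal N_X$ be the set of all $p\in\mathcal N$ for which $Z_p$ meets $X$, and put $N=|\mathcal N_X|$. For each such $p$, choose $q_p\in Z_p\cap X$. Consider the $N\times N$ matrix
$$T_{p',p}=\frac{P_{p'}(q_p)}{P_p(q_p)}\qquad(p',p\in\mathcal N_X).$$
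Its diagonal entries equal $1$. By (9) and Lemma 3.11, each column satisfies
$$\sum_{p'}T_{p',p}^2=\frac{\sum_{p'}g_{p'}(q_p)^{2k}}{g_p(q_p)^{2k}}\le4^k(2m)^{2km^2}=:C_0.$$
Inequality (1) gives
$$\operatorname{rank}T\ge\frac{N^2}{C_0N}=\frac N{C_0}.$$

The matrix $T$ arises by evaluating the polynomials $P_{p'}$ at points of $X$ and rescaling columns. Its rank is thus at most the dimension of the span of their restrictions to $X$. This proves property 3. ∎

Theorem 3.1 is now proved, and with it all the results of Section 1.4.

## 4 Lower bounds

The exponents in Theorem 1.2 and Corollary 1.4 are optimal even for linear polynomials.

**Proposition 4.1.** *For $n\ge d$, there is a set $F$ of at most $n$ linear polynomials with the following property. For every $e\le d$, each partition of $\mathbb R^d$ into $F$-invariant sets has at least $(n/d)^e$ parts that meet $\mathbb R^e\times\{0\}^{d-e}$.*

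*Proof.* Put $t=\lfloor n/d\rfloor$, and take the polynomials $x_i-j$ for $i\in[d]$ and $j\in[t]$. They realize $(2t+1)^e\ge(n/d)^e$ sign vectors on the given subspace. Points with different sign vectors lie in different parts. ∎

It is also necessary to introduce new polynomials.

**Proposition 4.2.** *Let $F=\{f_1,\dots,f_n\}$ with $f_i=y-2ix+i^2$. An $F$-invariant set that is defined by a conjunction of sign conditions on members of $F$, and that contains a model of the formula $\varphi$ of Example 1.1, needs all $n$ conditions.*

*Proof.* Every condition used must be of the form $f_j>0$. Suppose that the condition on $f_i$ is absent. At the point $(i,i^2)$ we have $f_j=(i-j)^2$ for all $j$. This point belongs to the set and is a zero of $f_i$, contradicting invariance. ∎

## 5 Conclusions and future work

An arrangement of $n$ surfaces of bounded degree in $\mathbb R^d$ can be decomposed into $O(n^d)$ pieces of constant complexity. In logical terms, every Boolean combination of $n$ polynomial constraints of bounded degree in $d$ variables has a disjunctive normal form with $O(n^d)$ mutually exclusive terms of bounded width.

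### 5.1 Generalization and other theories

The covering uses only that the functions in $F$ lie in a vector space of bounded dimension. Polynomials enter through the growth of the function $h_X$. Theorem 1.3 therefore applies to any finite-dimensional space of real functions on any set. The resulting decomposition is small whenever products of at most $t$ of these functions span a space of small dimension.

### 5.2 Future work

- *Remove the logarithm from Corollary 1.5.* The standard argument for cuttings of size $O(r^d)$ [12] uses decompositions that are determined locally by the input. Our choice of $\mathcal N$ does not have this property.
- *Construct the decomposition efficiently.* We have proved an existence theorem and have not analyzed running time. The constants are large and depend on $D$ through the dimension of the linearization.
- *Bound the vertical decomposition.* Our pieces are not those of the vertical decomposition, and they need not form a cell complex. The size of that particular decomposition remains undetermined by our results.

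## Appendix A Comparing boxes and balls

### A.1 The distance estimate in Lemma 3.5

We have already shown that $q\in U$, that $p$ and $q$ have the same sign vector, and that
$$|L_f(q)-L_f(p)|\le m\eta,\qquad |L_f(p)|\ge\frac1K,\qquad |L_f(q)|\ge\frac1{2K}.$$
For $s=\sigma(f)$, equations (6) and (7) give
$$|a_{f,t}(q)-a_{f,t}(p)|\le\frac{\eta}{|L_f(q)|}+\frac{|u_{st}(p)|\,m\eta}{|L_f(p)L_f(q)|}\le2K\eta+2mK^4\eta\le4mK^4\eta.$$
In particular, all entries $a_{f,t}$ have modulus at most $3K^3$ at both points.

For an $m$-tuple $B'$, let $J_{B'}$ be the modulus of the determinant in (2). Expanding the determinant gives
$$|J_{B'}(q)-J_{B'}(p)|\le\gamma,\qquad\text{where }\gamma=K^{O(1)}\eta.$$
Put $J=\max_{B'}J_{B'}$. Then $|J(q)-J(p)|\le\gamma$, and $J\ge J_B=1$ at both points. By (2), $\omega_{B'}=J_{B'}/J$. Hence
$$|\omega_{B'}(p)-\omega_{B'}(q)|\le\frac{|J_{B'}(p)-J_{B'}(q)|}{J(p)}+\omega_{B'}(q)\,\frac{|J(q)-J(p)|}{J(p)}\le2\gamma.\qquad∎$$

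### A.2 Proof of Lemma 3.7

Work in the home frame $(B,\sigma)$ of $p$. Since $\rho(p,q)<1$, the two points have the same sign vector. Consequently, $a_{f,s}(p)$ and $a_{f,s}(q)$ have the same sign for all $f$ and $s$. Moreover, $\omega_B(p)=1$ and $\omega_B(q)\ge1-\delta\ge1/2$. By (3),
$$|a_{f,s}(q)-a_{f,s}(p)|=\left|\frac{\omega_{B[s\to f]}(q)}{\omega_B(q)}-\omega_{B[s\to f]}(p)\right|\le2\delta+2\delta=4\delta.$$
Together with (4) and $\delta\le1/(8m)$, this gives $|a_{f,\sigma(f)}(q)|\ge1/(2m)$. Thus $q\in\operatorname{Ch}(B,\sigma,2m)$.

Finally, let $f=f_{st}$. Since $\sigma(f)=s$ selects a largest term at $p$, we have $|u_{st}(p)|\le1$. Therefore
$$|u_{st}(q)-u_{st}(p)|\le\frac{|a_{f,t}(q)-a_{f,t}(p)|+|u_{st}(p)|\,|a_{f,s}(q)-a_{f,s}(p)|}{|a_{f,s}(q)|}\le16m\delta.$$
The forms $b_s$ have the same signs at $p$ and $q$, so $q\in\operatorname{Box}(p,16m\delta)$. ∎
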